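\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof: }\ignorespaces}
  {\hspace*{\fill}$\Box$\medskip}
\newcommand{\lev}{\mathrm{lev}}

\title{Catenation versus Finger Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst case cost of catenating lists in which the $d$-th
element from either end can be found in $O(\log d)$ time. Kaplan and Tarjan
gave purely functional lists of this kind with $O(\log\log N)$ catenation,
where $N$ bounds the length of a list, and it has remained open whether
constant time is possible. It is not: on a pointer machine, constant time
catenation rules out every search bound that is $o(d)$, even without
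persistence. The optimal catenation time is $\Theta(\log\alpha(N))$, where
$\alpha$ is the inverse Ackermann function. The upper bound is attained by a
purely functional structure for catenation and search, built from heavy
paths and weighted stacks.
\end{abstract}

\section{Introduction}

Finger search trees have been known for nearly fifty years
\cite{gmpr,kosaraju}. With a finger at each end of a list, they find the
$d$-th element from an end in $O(\log d)$ time, however long the list is.
Catenation is a second operation whose cost need not depend on the length:
even purely functional deques can be catenated in constant time \cite{kt99}.

If each list is used only once and amortized bounds suffice, the two
guarantees are easy to combine. A catenation then costs at most the logarithm
of the shorter length, and these costs add up to $O(n)$ when a list is
assembled from $n$ single elements.

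This article shows that the combination cannot be de-amortized, and measures
by how much it fails.

\paragraph{The model.}
We maintain lists of length at most $N$, where $N$ is known in advance, under
three operations. We may \emph{make} a list of one element, \emph{catenate}
two lists $X$ and $Y$ into $XY$, and \emph{search} a list for one of its
elements. The element is specified by its position or, when the lists are
sorted, by its key. In the sorted case all keys of $X$ must precede those of
$Y$. We write $d$ for the rank of the element counted from the nearer end.
All time bounds are worst case, and $\log x$ means $\log_2\max(x,2)$.

The machine is a deterministic pointer machine. Memory consists of records
with at most $b$ pointers each, for a constant $b\ge2$, and some non-pointer
data. An element is a record without pointers, keys can only be compared, and
a search must return a pointer to the element. A list is given by a pointer
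to one record, its \emph{handle}. An operation \emph{touches} a record when
it receives a pointer to it as an argument, reads a pointer to it from a
touched record, or creates it. It may write only in touched records, and only
pointers to touched records. Its time is at least the number of records it
touches. There is no global state other than read-only tables, from which no
element can be reached.

A structure is \emph{purely functional} if records never change after their
creation. Its lists can then be reused freely. Our lower bound permits
mutation, destruction of the arguments of a catenation, and unlimited
computation on non-pointer data. Our upper bound is purely functional and uses
unit cost arithmetic on integers of $O(\log N)$ bits.

We use the Ackermann functions $A_0(x)=x+1$ and
$A_{\tau+1}(x)=A_\tau^{(x+2)}(x)$, where the superscript denotes iteration,
and we let $\alpha(N)$ be the least $\tau$ with $A_\tau(0)\ge N$. The value
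$A_\tau(x)$ increases with both $\tau$ and $x$, and exceeds both. Also,
$A_1(x)=2x+2$, $A_2(x)\ge2^x$, and $A_\tau(A_\tau(x))\le A_{\tau+1}(x)$.

\paragraph{Prior works}
Driscoll, Sleator and Tarjan \cite{dst} studied persistent lists with
catenation. Kaplan and Tarjan \cite{kt99} obtained purely functional deques in
which catenation and all operations at the ends take constant time; these
were recently implemented and verified \cite{vwgp}. In such a deque, the
$d$-th element is found in $O(d)$ time by repeated pops.

For sorted lists, Kaplan and Tarjan \cite{kt96} gave a purely functional
structure with search, insertion and deletion in $O(\log d)$ time and
catenation in $O(\log\log s)$ time, where $s$ is the shorter length. They
asked whether catenation can be made constant. Brodal, Makris and Tsichlas
\cite{bmt} achieved this by giving up the fingers: their searches and updates
take time logarithmic in the length of the list. They left open whether
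finger search is compatible with constant time catenation. The finger trees of
Hinze and Paterson \cite{hp} catenate in $O(\log s)$ time. We know of no
earlier superconstant lower bound.

A static form of the question is \emph{fringe access} in a straight-line
program, where the lists are the strings derived by the $g$ rules of a
grammar. Bille et al.\ \cite{bccg} obtained $O(\log d+\log\log N)$ time in
$O(g)$ space. Ganardi \cite{ganardi} reduced the additive term to any fixed
iterate of the logarithm, and removed it using $O(g\log^*N)$ space. Both
results are for the word RAM.

Our starting point is the method of Bose, Collette, Fagerberg and Langerman
\cite{bcfl} for de-amortizing binary search trees. They cut an arbitrary tree
into heavy paths and store what hangs from each path in weighted stacks,
called \emph{pop-tarts}. The tree becomes shallow, and a local change costs
only a constant number of stack operations. We apply this idea to the tree of
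catenations that produced a list, with many notions of a heavy child at once.

\paragraph{Our results}
The question left open in \cite{kt96,bmt} has a negative answer, even when
searches may be much slower than logarithmic:
\begin{itemize}
\item If catenation takes constant time, then the search time cannot be
bounded by any function of $d$ that is $o(d)$. Thus the $O(d)$ bound of
catenable deques cannot be improved.
\item If searches take $O(d^{1-\varepsilon})$ time for a constant
$\varepsilon>0$, then catenation takes $\Omega(\log\alpha(N))$ time.
\end{itemize}
The second bound is tight:
\begin{itemize}
\item There are purely functional lists with $O(\log d)$ search and
$O(\log\alpha(N))$ catenation.
\end{itemize}
As a by-product, fringe access takes $O(\log d)$ time in
$O(g\log\alpha(N))$ space, or $O(\log d+\log^*N)$ time in $O(g)$ space.

The lower bounds remain valid when further operations are required, so they
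apply to the sorted lists of \cite{kt96}. The upper bound covers the three
operations of our model, which include insertion at the ends. It does not
cover deletion, splitting, or insertion in the interior.

\paragraph{Structure of paper}
Section~\ref{sec:stacks} builds persistent pop-tarts with constant worst case
push time. Section~\ref{sec:ropes} uses them to search a list in time
logarithmic in its length, and Section~\ref{sec:finger} adds the fingers. The
lower bounds are in Section~\ref{sec:lower}, which can be read independently.

\section{Persistent Pop-Tarts}\label{sec:stacks}

Our stacks hold \emph{entries} with positive integer weights, of total weight
at most $N$. They support pushes and searches; we never need to pop. An entry
of weight $w$ occupies $w$ consecutive \emph{positions}, numbered from the
top of the stack. Each entry records the weight beneath it when it is pushed.
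Its positions in any later version of the stack can therefore be computed in
constant time from the total weight of that version.

Let $n_j=2^{2^j}$, and let $\Lambda$ be the least $j\ge0$ with $n_j\ge N$. In
computations we replace $n_j$ by $n_\Lambda$ when $j>\Lambda$, which affects
none of the comparisons below.

We describe three pop-tarts. The second and the third add information to the
first.

\paragraph{Plain pop-tart.}
The layout is that of the Cherry Pop-tart of \cite{bcfl}. Its carries are
scheduled by the regular counter of Clancy and Knuth \cite{ck}, represented
as in \cite{kt99}.

A \emph{$\gamma$-crumb} is a perfect binary tree whose leaves are $2^\gamma$
consecutive entries. Each of its nodes stores pointers to its first and last
entries, and the largest weight of its entries. The stack is divided, from top
to bottom, into layers $0,1,2,\dots$, and layer $\gamma$ consists of one, two
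or three $\gamma$-crumbs. A \emph{carry} at a layer $\gamma$ with three crumbs
merges the lower two and moves the result to the top of layer $\gamma+1$,
creating that layer if necessary. We say that the merged crumb \emph{leaves}
layer $\gamma$.

A push adds a $0$-crumb to layer $0$. It then finds the first layer that does
not have exactly two crumbs and, if that layer has three, performs one carry
there.

\begin{lemma}\label{lem:plain}
A plain pop-tart can be implemented purely functionally with $O(1)$ time per
push. Suppose we can test in constant time whether a sought entry lies
strictly below a given entry. If it is the $i$-th entry from the top, then it
can be found in $O(\log i)$ time. In particular, the entry at position $q$ can
be found in $O(\log q)$ time.
\end{lemma}
\begin{proof}
Write down the numbers of crumbs in the successive layers and erase the
$2$'s. We claim that between pushes this word neither starts with $3$ nor
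contains $33$. This holds after the first push. Adding a crumb to layer $0$
either erases the initial $1$ or prepends a $3$, so it creates no $33$.
Suppose the word now starts with $3$. Then the layer following that of the $3$
does not have three crumbs, and the carry is possible. It changes the $3$ to
$1$. It also erases the $1$ that follows, or inserts a $3$ before a $1$ or at
the end, or appends a $1$. In each case the claim is restored.

Group the layers into runs, starting a new run at layer $0$ and at each layer
that does not have two crumbs. Store each run as a linked list, and keep a
linked list of the runs. The layer of the carry heads the first or the second
run, and still heads it afterwards. The next layer, if it exists, is second in
that run or heads the next run. In the first case it goes from two crumbs to
three, and the tail of the run becomes a run of its own. In the second case it
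goes from one crumb to two, and a run of one layer is put in front of the next
run. All these changes copy $O(1)$ list cells.

The layers can be enumerated in constant time each. At least $2^\gamma-1$
entries precede layer $\gamma$, so the $i$-th entry is in a layer
$\gamma\le\log i$. We scan the crumbs until we reach it and descend in its
crumb, each time testing against the last entry of a subtree.
\end{proof}

\paragraph{Marked pop-tart.}
We will need to skip a long sequence of light entries faster than
Lemma~\ref{lem:plain} allows. To this end, layer $\gamma$ stores $n_\gamma$
and a \emph{mark}. The mark points to the most recent crumb that left the
layer and contained an entry of weight greater than $n_\gamma$, if there has
been one.

\begin{lemma}\label{lem:marked}
A marked pop-tart satisfies Lemma~\ref{lem:plain}. Given $j$, it also finds
the topmost entry of weight greater than $n_j$, or reports that there is none,
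in $O(j+1)$ time.
\end{lemma}
\begin{proof}
A carry updates one mark in constant time. For the query, scan the crumbs of
layers $0,\dots,j$ for one whose largest weight exceeds $n_j$. All other
entries have left layer $j$, and they did so from the bottom of the stack
upwards. So if the scan fails, the required entry, if any, is in the crumb
marked at layer $j$. Descend in the crumb using the stored largest weights.
\end{proof}

\paragraph{Biased pop-tart.}
This stack plays the role of the Chocolate Pop-tart of \cite{bcfl}, whose push
bound is amortized. It is created with a parameter $R\le N$, and its total
weight must stay below $2R$. Layer $\gamma$ stores $n_\gamma$ and an
\emph{icing}. This is a plain pop-tart whose entries are the crumbs of weight
at least $R/n_\gamma$ that have left the layer.

\begin{lemma}\label{lem:biased}
A biased pop-tart takes $O(1)$ time per push. It finds the entry at a given
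position in $O(\log(R/w))$ time, where $w$ is the weight of that entry.
\end{lemma}
\begin{proof}
A carry pushes at most one crumb on one icing. The crumbs in the icing of
layer $\gamma$ are disjoint, so there are fewer than $2n_\gamma$ of them, and
they are ordered by position. By Lemma~\ref{lem:plain}, in $O(2^\gamma)$ time
we can find the one containing a given position or see that there is none.

For $\gamma=0,1,2,\dots$, look for the position in layer $\gamma$ and then in
its icing. On finding a crumb that contains it, descend in that crumb. Let
$\gamma$ be least with $w\ge R/n_\gamma$. The entry is in one of the layers
$0,\dots,\gamma$, or it has left layer $\gamma$ in a crumb of weight at least
$w$, which is in the icing. The total time is therefore $O(2^\gamma)$. If
$\gamma\ge1$ then $n_{\gamma-1}<R/w$, so $2^\gamma<2\log(R/w)$.
\end{proof}

\section{Ropes}\label{sec:ropes}

We next apply the heavy path simulation of \cite{bcfl} to a tree of
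catenations. The resulting bounds are those of \cite{bmt}, and biased search
along heavy paths is also the basis of \cite{blrssw}. We include the short
construction since Section~\ref{sec:finger} uses it as a component.

The \emph{scale} of a list $Z$ is the power of two $R$ with $R\le|Z|<2R$. A
\emph{rope} of scale $1$ is a single element. A rope of scale $R>1$ consists
of two biased pop-tarts with parameter $R$, called left and right. Their
entries are ropes of smaller scale, weighted by length. The rope represents
the left entries from top to bottom, followed by the right entries from bottom
to top. It also stores its length, its scale, and its first and last elements.

To \emph{join} ropes for $X$ and $Y$, let $R$ be the scale of $XY$. It is the
larger of the two scales or twice that, and $X$ and $Y$ cannot both have scale
$R$. If $X$ has scale $R$, push $Y$ on the right stack of $X$. If $Y$ has
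scale $R$, push $X$ on the left stack of $Y$. Otherwise create two new stacks,
holding $X$ and $Y$ respectively.

\begin{lemma}\label{lem:rope}
Ropes can be joined in $O(1)$ time, and a rope for $Z$ can be searched in
$O(\log|Z|)$ time.
\end{lemma}
\begin{proof}
A join makes at most two pushes. A search moves from a rope of scale $R$ to an
entry of scale $R'\le R/2$ and weight at least $R'$. By
Lemma~\ref{lem:biased} this costs $O(\log(R/R'))$, and these costs telescope.
\end{proof}

\section{Finger Search}\label{sec:finger}

We describe searches from the left end. Every list carries a second, mirrored
copy of the structure for searches from the right end.

The \emph{level} $\lev(Z)$ is the least $j\ge0$ with $|Z|\le n_j$. Such
doubly exponential classes are also used in \cite{bccg,ganardi}. Every list
stores a rope for itself, so a list of level at most $j$ can be searched in
$O(2^j)$ time. To find a position $p\le n_j$ in a longer list, we want to
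reach a piece of level at most $j$ that contains it.

\paragraph{Paths.}
Let $P$ be a partition of the nonnegative integers into intervals. Write
$X\equiv_P Z$ if the levels of $X$ and $Z$ lie in the same interval. We define
a sequence $D_P(Z)$ of lists. It is empty if $Z$ is a single element. If $Z$
was obtained by catenating $X$ and $Y$, then
\[
D_P(Z)=\begin{cases}
D_P(X) & \text{if } X\equiv_P Z \quad\text{(type 1)},\\
X \text{ followed by } D_P(Y) & \text{if } X\not\equiv_P Z
   \text{ and } Y\equiv_P Z\quad\text{(type 2)},\\
(X,Y) & \text{otherwise}\quad\text{(type 3)}.
\end{cases}
\]
In other words, we regard a child in the same interval as heavy, follow the
heavy path down from $Z$, and collect what hangs to its left, together with
the two children of its last node.

\begin{lemma}\label{lem:path}
The members of $D_P(Z)$ catenate to a prefix of $Z$, and their levels lie in
lower intervals than $\lev(Z)$. If the interval containing $\lev(Z)$ starts at
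$m\ge1$, then this prefix is longer than $n_{m-1}$.
\end{lemma}
\begin{proof}
We use induction on $|Z|$. A single element has level $0$, so there is nothing
to prove for it. Type 1 inherits all three claims from $X$. Type 2 inherits
them from $Y$, since $X$ lies in a lower interval. In type 3 both $X$ and $Y$
lie in lower intervals, and the prefix is $Z$ itself, whose level is at least
$m$.
\end{proof}

\paragraph{Tiers.}
We use a hierarchy of partitions, of the kind familiar from range queries
\cite{yao,as}. The intervals of $P_0$ are single levels. An interval of
$P_{\tau+1}$ that starts at $m$ is the union of $m+2$ consecutive intervals of
$P_\tau$. By induction, an interval of $P_\tau$ that starts at $m$ is
$[m,A_\tau(m))$. Let $a$ be the least $\tau\ge1$ with $A_\tau(0)>\Lambda$.
Then $a\le\alpha(N)+1$, and all levels that occur lie in the first interval
of $P_a$. We call $0,\dots,a-1$ the \emph{tiers} and write $D_\tau$ for
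$D_{P_\tau}$.

Keeping a separate stack for each $D_\tau(Z)$ would cost $\Theta(a)$ per
catenation. We let the tiers share their pushes. Fix a balanced binary tree
whose leaves are the tiers in order, of height $h=O(\log a)$. Each list has a
\emph{tier tree} of this shape, with a \emph{label} at every node. A label is
a marked pop-tart. Each of its entries is either a list or a \emph{bundle}. A
bundle in a label at depth $\delta$ is a nonempty label from depth
$\delta-1$, so bundles are nested at most $h$ deep.

Reading a label from top to bottom, and expanding its bundles recursively,
gives a sequence of lists. A nonempty label stores a rope for the catenation
of this sequence. Thus every entry has a rope, and we take its length as the
weight of the entry. A push on a label includes one join of ropes and takes
$O(1)$ time. We maintain the following \emph{tier invariant}:
\begin{quote}
In the tier tree of $Z$, reading the labels on the path from the root to leaf
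$\tau$ gives $D_\tau(Z)$.
\end{quote}

Positions very close to the end need separate treatment. Let
$J=\lceil4\log a\rceil$. For $0\le j<J$, let $Q_j$ be the partition into
$[0,j]$ and $[j+1,\infty)$. The list $Z$ stores $D_{Q_j}(Z)$ in a plain
pop-tart, its $j$-th \emph{guard}, with lengths as weights. The guards are
kept in a linked list, ordered by $j$.

Finally, we use a read-only table. It holds the tier tree with all labels
empty and the list of empty guards, which are all that a single element needs.
It also holds a linked list with a record for each level $\ell\le\Lambda$.
This record contains $n_\ell$ and a balanced search tree on the nondecreasing
sequence $e_0(\ell),\dots,e_{a-1}(\ell)$. Here $e_\tau(\ell)$ is the first
level beyond the interval of $P_\tau$ that contains $\ell$, or $\Lambda+1$ if
that is smaller. The table is built once, in $O(a(\Lambda+1))$ time and space.
Every list points to the record of its level.

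\begin{lemma}\label{lem:cat}
The representation of $Z=XY$ can be computed from those of $X$ and $Y$ in
$O(\log a)$ time, without changing them.
\end{lemma}
\begin{proof}
The level of $Z$ exceeds the larger level of $X$ and $Y$ by at most one, since
$2n_j\le n_{j+1}$. So it is found in constant time. The rope takes one join,
and each of the $J$ guards takes at most two pushes, by the definition of
$D_P$.

Each partition $P_{\tau+1}$ is coarser than $P_\tau$. Hence, as $\tau$
increases, the catenation is first of type 3, then of type 2, and then of
type 1, where some of these ranges may be empty. We have $X\equiv_{P_\tau}Z$
exactly when $\lev(Z)<e_\tau(\lev(X))$, and likewise for $Y$. Two searches in
the table therefore give the three ranges.

We build the tier tree recursively. A call receives two subtrees $U$ and $V$
over the same tiers. For each of these tiers $\tau$, the path to $\tau$ reads
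$D_\tau(X)$ in $U$ and $D_\tau(Y)$ in $V$. The first call receives the tier
trees of $X$ and $Y$. There are four cases.
\begin{itemize}
\item If all the tiers have type 1, return $U$.
\item If all have type 2, return $V$ with $X$ pushed on its root label.
\item If all have type 3, return the corresponding empty subtree with $Y$ and
then $X$ pushed on its root label.
\item Otherwise, push the root label of $U$, if it is nonempty, as a single
bundle on the labels of both children of that root. Do the same in $V$.
Recurse on the two left subtrees and on the two right subtrees. Return a node
with an empty label and the two results as children.
\end{itemize}
Every modified node is copied. In the last case the recursive calls satisfy
the precondition, and in all cases the result reads $D_\tau(Z)$ for each of
its tiers. The last case occurs at most twice per depth, and each call does
constant work apart from recursion.
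\end{proof}

\paragraph{Searching.}
Suppose we seek position $p$ of $Z$, and let $j\ge0$ be least with
$p\le n_j$. Then $2^j=O(\log p)$.

If $\lev(Z)\le j$, we search the rope of $Z$. If $\lev(Z)>j$ and $j<J$, we use
the $j$-th guard. By Lemma~\ref{lem:path}, it covers more than $n_j$ positions
with lists of level at most $j$. We find the list containing position $p$ by
Lemma~\ref{lem:plain} and search its rope. Both cases take $O(2^j)$ time.

Otherwise we maintain a list $Y$ of level greater than $j$, the position
$q\le p$ of the target in $Y$, and a tier $\tau$. Initially these are $Z$, $p$
and $a-1$. A \emph{step} walks from the root to leaf $\tau$ in the tier tree
of $Y$, adding up the weights of the labels until they reach $q$. If they never
do, the step \emph{fails}: we decrease $\tau$ by one and keep $Y$ and $q$.

If the step does not fail, it has found the label containing the target, and
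we \emph{open} that label as follows. By Lemma~\ref{lem:marked}, find its
topmost entry $e$ of weight greater than $n_j$. The position of the target in
the label is at most $n_j$, so the target cannot be below $e$.
\begin{itemize}
\item If $e$ does not exist, or the target is above $e$, then the target is in
an entry of weight at most $n_j$. Find this entry by Lemma~\ref{lem:plain},
search its rope, and stop. This takes $O(2^j)$ time.
\item If the target is in $e$ and $e$ is a bundle, open $e$.
\item If the target is in $e$ and $e$ is a list, replace $Y$ by $e$, adjust
$q$, and begin a new step in the same tier. Note that $\lev(e)>j$.
\end{itemize}

\begin{lemma}\label{lem:search}
This procedure finds position $p$ in $O(2^j)$ time.
\end{lemma}
\begin{proof}
It remains to treat the case $\lev(Z)>j\ge J$. We claim that, while we are in
tier $\tau$, the level of $Y$ stays in one interval of $P_{\tau+1}$, and that
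this interval starts at some $m\le j$.

For $\tau=a-1$ the claim holds with $m=0$. Replacing $Y$ lowers its level but
keeps it above $j\ge m$, so the level stays in the same interval. Now suppose
that a step fails in tier $\tau$, and let $m'$ be the start of the interval of
$P_\tau$ containing $\lev(Y)$. Then $q$ exceeds the total length of
$D_\tau(Y)$. By Lemma~\ref{lem:path}, either $m'=0$ or $n_{m'-1}<q\le n_j$. In
both cases $m'\le j$, which is the claim for tier $\tau-1$. For $\tau=0$ we
would have $m'=\lev(Y)>j$, so no step fails in tier $0$.

The interval in the claim consists of $m+2\le j+2$ intervals of $P_\tau$. By
Lemma~\ref{lem:path}, each replacement of $Y$ moves to a lower one. Hence there
are at most $j+2$ steps in each tier. A step visits at most $h+1$ nodes and
opens at most $h+1$ labels, at a cost of $O(j+1)$ each. Adding the single final
search, the time is
\[
O\big(a\log a\cdot(j+2)^2+2^j\big).
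\]
Since $j\ge J$, we have $a\log a\le a^2\le2^{j/2}$. Also
$(j+2)^2=O(2^{j/2})$, and the bound follows.
\end{proof}

A search by key is almost the same. Once $j$ is fixed, positions are used only
to decide whether the target lies before, in, or after an entry, a crumb or a
label. Comparing its key with the first and last keys of that piece decides
this in constant time. As $j$ is not known, we try $j=0,1,2,\dots$ from both
ends. We abandon a trial when it exceeds the time bound of
Lemma~\ref{lem:search} or cannot continue, and we accept an element only if it
has the required key. At the latest, the trial from the nearer end with the
least $j$ such that $d\le n_j$ succeeds. The costs form a geometric series.
This proves the upper bound.

\begin{theorem}\label{thm:upper}
There is a purely functional representation of lists of length at most $N$ in
which making a list takes $O(1)$ time, catenation takes $O(\log\alpha(N))$
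time and space, and a search by position or by key takes $O(\log d)$ time, all
in the worst case. It uses a read-only table that is computed once in
$O(\alpha(N)\log\log N)$ time.
\end{theorem}

\begin{corollary}
Consider a straight-line program with $g$ binary rules whose longest string
has length $N$. The symbol at distance $d$ from an end of any of its strings
can be found in $O(\log d)$ time using $O(g\log\alpha(N))$ space, or in
$O(\log d+\log^*N)$ time using $O(g)$ space.
\end{corollary}
\begin{proof}
Perform one catenation per rule. As $g=\Omega(\log N)$, the table has size
$O(g)$, and the first bound follows. For the second, drop the guards and keep
exactly the tiers $0,\dots,3$. Catenation then takes constant time. Searches
start in tier $3$, where they make at most $\lambda$ steps, $\lambda$ being the
number of intervals of $P_3$ that meet $[0,\Lambda]$. The analysis of the lower
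tiers is unchanged. The time is $O(2^j+(j+1)\lambda)=O(2^j+\lambda^2)$.
Consecutive intervals of $P_3$ start at levels $m$ and $A_3(m)$, where
$A_3(m)\ge2m+2$ and $\log^*A_3(m)\ge m$. Hence $\lambda=O(\log\log^*N)$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We now show that the construction is optimal. Fix a structure for lists of
length at most $N$ in which a catenation touches at most $t$ records. We view
memory as a directed graph. We omit the tables, since they lie on no path to
an element. The \emph{depth} of an element in a list is its distance from the
handle. A search for an element touches at least as many records as its depth.

Lists built separately from distinct elements occupy disjoint sets of records.
Since keys are only compared, repeating the construction of a list on new
elements gives an isomorphic graph, which we call a \emph{fresh copy}. The
adversary will use each list in at most one catenation. It can thus assign keys
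in left to right order at the end, and all its lists are sorted.

The first step is to show that, among sufficiently many catenated lists, one
designated element must sink.

\begin{lemma}\label{lem:sink}
Let $k=2b^{2t}$. Let $X_1,\dots,X_k$ be separately built lists of total length
at most $N$, and let $x_i$ be an element of depth $d_i$ in $X_i$. After the
lists are catenated into $X_1X_2\cdots X_k$, some $x_i$ has depth at least
$d_i+1$.
\end{lemma}
\begin{proof}
Call the graph before these $k-1$ catenations the \emph{old} graph. Let $h_i$
be the handle of $X_i$, and let $G_i$ be the set of records reachable from
$h_i$ in the old graph. The sets $G_i$ are disjoint. Let $S$ be the set of
records touched by the catenations, and let $S_i=S\cap G_i$. Then $|S|<kt$.

Every pointer written by the catenations leads to a record that has already
been touched. So a record of $G_i$ other than $h_i$ is first touched through an
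old pointer, which comes from a record of $S_i$. It follows that every record
of $S_i$ is within distance $|S_i|-1$ of $h_i$ in the old graph.

Let $h\in S$ be the final handle. Take a shortest path from $h$ to $x_i$ in the
final graph, and let $v_i$ be the last record of $S$ on it. The pointers that
follow $v_i$ on this path lead to untouched records, so they are all old. Hence
$v_i\in S_i$, and the part of the path from $v_i$ to $x_i$ has length at least
$d_i-(|S_i|-1)$. In particular, the records $v_i$ are distinct.

At least $k/2=b^{2t}$ indices satisfy $|S_i|\le2t$. Fewer than $b^{2t}$ records
are within distance $2t-1$ of $h$. So for one of these indices, $v_i$ is at
distance at least $2t$ from $h$. The depth of $x_i$ is then at least
$2t+d_i-(2t-1)=d_i+1$.
\end{proof}

An element that sinks is also pushed away from the left end, which entitles it
to a slower search. The adversary therefore arranges for it to sink many times
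while being pushed by the same amount each time. The resulting nested
repetition is in the tradition of Tarjan's lower bound for set union
\cite{tarjan79}.

\begin{theorem}\label{thm:lower}
Let $F$ be a nondecreasing function. Suppose that, for lists of length at most
$N$, a catenation touches at most $t$ records and a search for the $d$-th
element from the left touches at most $F(d)$ records.
\begin{enumerate}
\item If $F(d)=o(d)$, then $N$ is bounded in terms of $F$, $b$ and $t$. In
particular, $t$ cannot be a constant independent of $N$.
\item If $F(d)\le c\,d^{1-\varepsilon}$ for constants $c\ge1$ and
$0<\varepsilon<1$, then $t=\Omega(\log\alpha(N))$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $s\ge0$, let $\mu(s)$ be the largest integer $r\ge0$ with $r\le F(1+rs)$.
It is finite because $F(d)=o(d)$, and it is nondecreasing in $s$.

The adversary keeps $k=2b^{2t}$ \emph{slots}, each holding a list with one
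designated element. Initially all of these lists are single elements. As long
as the total length of the slots is at most $N$, it plays the following
\emph{round}:
\begin{quote}
Catenate fresh copies of the $k$ lists in order. By Lemma~\ref{lem:sink}, the
designated element of some slot $i$ has become deeper. \emph{Replace} the list
in slot $i$ by the result, with that element designated. \emph{Reset} slots
$i+1,\dots,k$ to single elements, and leave slots $1,\dots,i-1$ unchanged.
\end{quote}

Suppose that slot $i$ has been replaced $r$ times since it was last reset, or
since the start. During this period the earlier slots have not changed; let $s$
be their total length. The designated element of slot $i$ now has position
$1+rs$ and depth at least $r$, in a list of length at most $N$. Hence
$r\le F(1+rs)$, and so
\begin{equation}\label{eq:mu}
r\le\mu(s).
\end{equation}
Every round increases the vector of these $k$ counts lexicographically, and
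each count is at most $\mu(N)$. The game therefore ends, and it ends with total
length greater than $N$.

We bound the total length in another way. Define nondecreasing functions by
\[
T_0(s)=s,\qquad \varphi_j(s)=2T_{j-1}(s),\qquad
T_j(s)=\varphi_j^{(\mu(s)+1)}(s).
\]
Consider a sequence of consecutive rounds that changes only the last $j$ slots.
Suppose it begins with single elements in these slots and with total length at
most $s$. We claim that the total length never exceeds $T_j(s)$ during the
sequence.

For $j=0$ there are no rounds. For $j\ge1$, let $i=k-j+1$. By \eqref{eq:mu},
slot $i$ is replaced at most $\mu(s)$ times. These replacements cut the
sequence into at most $\mu(s)+1$ parts, each of which satisfies the hypothesis
for $j-1$. A replacement at most doubles the total length: slot $i$ receives
the old total, and no other slot grows. So a part and the replacement that
follows it take the total length from at most $x$ to at most $\varphi_j(x)$.
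This proves the claim. Applying it to the whole game gives
\[
N<T_k(k),
\]
which is the first statement.

For the second statement, let $r,s\ge1$ satisfy $r\le F(1+rs)$. Then
$r\le c(2rs)^{1-\varepsilon}$, so $\mu(s)\le(2cs)^{1/\varepsilon}$. Hence there
is a constant $\tau_0\ge1$, depending only on $c$ and $\varepsilon$, such that
$\mu(s)+1\le A_{\tau_0}(s)$ for all $s\ge1$. We show by induction on $j$ that
$T_j(s)\le A_{\tau_0+3j}(s)$ for all $s\ge1$. This is clear for $j=0$. For
$j\ge1$, put $\tau=\tau_0+3(j-1)$ and $y=A_\tau(s)$. Since $2x\le A_\tau(x)$,
we have $\varphi_j(x)\le A_\tau(A_\tau(x))\le A_{\tau+1}(x)$. Since $y\ge s$
and $y\ge\mu(s)+1$,
\[
T_j(s)\le A_{\tau+1}^{(y)}(y)\le A_{\tau+2}(y)
\le A_{\tau+2}(A_{\tau+2}(s))\le A_{\tau+3}(s).
\]
Finally, put $\sigma=\tau_0+3k$. As $k\le A_\sigma(0)$, we get
$N<A_\sigma(k)\le A_\sigma(A_\sigma(0))=A_{\sigma+1}(0)$. Thus
$\alpha(N)\le\tau_0+6b^{2t}+1$, and $t=\Omega(\log\alpha(N))$.
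\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together show that the optimal
worst case catenation time for lists with $O(\log d)$ search is
$\Theta(\log\alpha(N))$, whether or not the lists are required to be purely
functional.

Two cases are not decided by these theorems. The adversary rebuilds its lists
for every round, so Theorem~\ref{thm:lower} says nothing about persistent
structures with amortized bounds, such as those based on lazy evaluation. Also,
when insertions and deletions must take $O(\log d)$ time as well, the optimal
catenation time lies between our $\Omega(\log\alpha(N))$ and the
$O(\log\log N)$ of \cite{kt96}.

\end{document}
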